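\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator{\inte}{int}

\numberwithin{corollary}{section}
\numberwithin{definition}{section}
\numberwithin{lemma}{section}
\numberwithin{problem}{section}
\numberwithin{proposition}{section}
\numberwithin{remark}{section}
\numberwithin{theorem}{section}

\begin{document}
\title{A dimension-free form of Rogers' covering theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
	We prove that a compact set $A\subset\mathbb R^n$ can be
	covered by $O(\Phi\log\Phi\log\log\Phi)$ translates of a
	centrally symmetric convex body $K$, where $\Phi=|A-K|/|K|$
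	and the implied constant does not depend on $n$.  This is
	optimal up to the factor $\log\log\Phi$, and it holds for all
	convex bodies up to a power of $\log n$.  We also verify
	Hadwiger's conjecture for polytopes with at most
	$2n-2\sqrt{n\ln(3n)}$ facets.
\end{abstract}

\maketitle

\section{Introduction}
Hadwiger's conjecture \cite{hadwiger} asserts that every convex body
$K\subset\mathbb R^n$ can be covered by $2^n$ translates of its
interior, or equivalently by $2^n$ smaller homothetic copies.  It is a
theorem for $n=2$ \cite{levi} and for $n=3$ \cite{ahz}.  In higher
dimensions it has been verified for classes whose structure can be
described, such as the strongly monotypic polytopes characterized by
Bui \cite{bui} and the primitive polytopes treated by Ivanov
\cite{ivanov}.  The asymptotic estimates for general bodies rest
instead on a covering argument of Rogers, which is the subject of this
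paper.

For a nonempty compact set $A\subset\mathbb R^n$, let $N(A,K)$ be the
least number of translates of $K$ that cover $A$.  Writing $|\cdot|$
for the volume, we put
\[
	\Phi=\Phi(A,K)=\frac{|A-K|}{|K|},\qquad L=\max\{1,\ln\Phi\}.
\]
The translate $v+K$ meets $A$ exactly when $v\in A-K$.  So $\Phi$ is
the number of translates one would expect to use if space could be
covered by $K$ without waste.  Rogers \cite{rogers} and Rogers and
Zong \cite{rogerszong} proved that
\begin{equation} \label{eq:rogers-zong}
	N(A,K)\le\Phi\cdot\vartheta(K)\le\Phi\cdot(n\ln n+n\ln\ln n+5n)
	\qquad(n\ge3),
\end{equation}
where $\vartheta(K)$ is the translative covering density of $K$.  (The
averaging argument in \cite{rogerszong} does not need $A$ to be
convex.)

Later proofs by Artstein-Avidan and Slomka \cite{artsteinslomka} and
by Nasz\'odi \cite{naszodi} start from a fractional covering, in which
the translates carry weights, and then round it.  Gorodzha
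\cite{gorodzha} recently found that $A-K$ may be replaced by $A+K$ in
the fractional step.  This gives the fractional version of Hadwiger's
conjecture, and the bound $2^n(n\ln n+n\ln\ln n+O(n))$ in the original
problem.  In all these results the rounding costs a factor of order
$n\log n$.

For coverings of the whole space this order cannot be lowered
\cite{openai}.  The sets $A$ that witness it are very large, however,
and one may ask whether the loss is due to the dimension or to the
size of $A$.

\begin{problem} \label{prob:main}
	How large can $N(A,K)$ be for a given value of $\Phi(A,K)$, if
	the dimension is arbitrary?
\end{problem}

For a centrally symmetric $K$, the usual packing argument and Lemma
\ref{lem:dilation} below give $N(A,K)\le\Phi(2A,K)\le\Phi^2$.  We are
not aware of a better dimension-free bound in the literature.  Our
main result is that the true exponent is $1$, and that $L$ can take
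over the role of $n$ in \eqref{eq:rogers-zong}.

\begin{theorem} \label{thm:symmetric}
	For every $n$, every centrally symmetric convex body
	$K\subset\mathbb R^n$ and every nonempty compact set
	$A\subset\mathbb R^n$,
	\[
		N(A,\inte K)\le 200\,\Phi\,L\log_2(4L).
	\]
\end{theorem}

This improves the order of the last bound in \eqref{eq:rogers-zong}
whenever $\Phi=e^{o(n)}$.  It answers Problem \ref{prob:main} for
symmetric bodies up to the factor $\log L$, because the examples of
\cite{openai} yield the following lower bound.

\begin{theorem} \label{thm:lower}
	There is an absolute constant $c>0$ such that, for arbitrarily
	large values of $\Phi$, some centrally symmetric convex body
	$K$ and some compact set $A$ satisfy $N(A,K)\ge c\,\Phi L$.
\end{theorem}

Theorem \ref{thm:symmetric} can also be read as a piercing theorem.

\begin{corollary} \label{cor:piercing}
	Let $K$ be a centrally symmetric convex body and let $\Omega$
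	be a measurable set of volume $1$, in any dimension.  Given
	$0<\epsilon<1$, put $\ell=\max\{1,\ln(1/\epsilon)\}$.  Then
	there is a set of at most $200\,\epsilon^{-1}\ell\log_2(4\ell)$
	points that meets every homothetic copy of $K$ of volume at
	least $\epsilon$ contained in $\Omega$.
\end{corollary}

For comparison, the $\epsilon$-net theorem of Haussler and Welzl
\cite{hausslerwelzl} has the VC-dimension as a factor, and for
homothets of a convex body the VC-dimension can be infinite already in
$\mathbb R^3$ \cite{naszoditaschuk}.  Theorem \ref{thm:lower} and
Corollary \ref{cor:piercing} are proved in Section \ref{sec:lower}.

Without symmetry the dimension survives, but only through its
logarithm.

\begin{theorem} \label{thm:general}
	There are absolute constants $C,\beta>0$ such that for every
	convex body $K\subset\mathbb R^n$ and every nonempty compact
	set $A\subset\mathbb R^n$,
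	\[
		N(A,\inte K)\le C\,\Phi\,L\log_2(4L)\,\ln^\beta(n+1).
	\]
\end{theorem}

For example, it is classical that one translate of $-nK$ covers $K$.
As $\Phi(K,-\frac ns K)\le e^s$, Theorem \ref{thm:general} shows that
for each fixed $s\ge1$ a polylogarithmic number of translates of
$-\frac ns K$ is enough, whereas \eqref{eq:rogers-zong} gives a number
of order $n\log n$.

Theorems \ref{thm:symmetric} and \ref{thm:general} are reduced to a
single estimate in Section \ref{sec:reduction}, and that estimate is
proved in Section \ref{sec:main-proof}.  The idea is explained first,
in Section \ref{sec:technique}.

We do not settle Hadwiger's conjecture, and we do not improve the
worst-case bound for it.  For a symmetric $K$, Theorem
\ref{thm:symmetric} covers each closed part $A$ of the boundary at a
cost governed by $\Phi(A,K)$ alone.  But for the whole boundary we have
$\Phi\le2^n$ with $L$ of order $n$, and the factor $n\log n$ returns.
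The conjecture does follow when the fractional covering is cheap
enough to pay for the rounding.  In Section \ref{sec:facets} we observe
that this happens for polytopes with somewhat fewer facets than the
cube.  No assumption on the normals is needed, in contrast with
\cite{bui,ivanov}.

\begin{theorem} \label{thm:facets}
	An $n$-dimensional polytope with at most $2n-j$ facets, where
	$1\le j\le n-1$, can be covered by fewer than
	$3n\,e^{-j^2/(4n)}\,2^n$ smaller homothetic copies.  In
	particular, Hadwiger's conjecture holds for polytopes with at
	most $2n-2\sqrt{n\ln(3n)}$ facets.
\end{theorem}

We leave open whether the factor $\log_2(4L)$ can be removed from
Theorem \ref{thm:symmetric}, and whether the dimension can be removed
from Theorem \ref{thm:general}.

\section{The main technique in proofs}
\label{sec:technique}
When $K$ is fixed we write $\Phi(S)=\Phi(S,K)$ for any nonempty
compact set $S$.  Note that $\Phi(S)\ge1$, and that
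$\Phi(S)\le\Phi(S')$ if $S\subseteq S'$.  We shall use the following
direct consequence of the Brunn--Minkowski inequality.  It matters
that $S$ need not be convex.

\begin{lemma} \label{lem:dilation}
	For every nonempty compact set $S$ and every $t\ge1$, we have
	$\Phi(tS)\le\Phi(S)^t$.
\end{lemma}
\begin{proof}
	Since $K$ is convex,
	\[
		S-K=\frac1t\,(tS-K)+\Bigl(1-\frac1t\Bigr)(-K).
	\]
	The Brunn--Minkowski inequality for compact sets gives
	$|S-K|\ge|tS-K|^{1/t}|K|^{1-1/t}$.  Now divide by $|K|$ and
	raise to the power $t$.
\end{proof}

The proofs of \eqref{eq:rogers-zong} in
\cite{artsteinslomka,naszodi} choose a $\delta$-net and cover it by
random or greedily chosen translates of a slightly shrunken copy of
$K$.  The dimension enters twice.  The shrinking costs a factor
$e^{O(\delta n)}$, which forces $\delta$ to be about $1/n$, and the
union bound over the net costs a factor $n\log(1/\delta)$.

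Lemma \ref{lem:dilation} reduces the first cost to $e^{O(\delta L)}$,
so that $\delta$ may be about $1/L$.  For a symmetric $K$ it also
bounds the logarithm of the size of the net by $O(L/\delta)$.  These
two remarks alone would give $O(\Phi L^2)$ translates, and the bound
on the net cannot be improved in general.

To go further we refine the net one scale at a time, as in chaining,
and we stop wherever it grows too fast.  Suppose that a piece of $A$
of diameter $\delta$ contains $e^D$ points at mutual distances of
order $\delta$.  Read backwards, Lemma \ref{lem:dilation} says that
the value of $\Phi$ on this piece is at least $e^{c\delta D}$.  A
random translate is then more likely to meet the piece, by this same
factor, and after enlarging the translate by $\delta$ we cover the
whole piece.  If $D$ is a large multiple of $L$, the gain
$e^{c\delta D}$ beats the cost $e^{O(\delta L)}$, so the piece never
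has to be refined.  Every other piece splits into only $e^{O(L)}$
smaller ones, and there are only $O(\log L)$ scales.

\section{Reduction of Theorems \ref{thm:symmetric} and
\ref{thm:general} to one estimate}
\label{sec:reduction}
The argument does not need $K$ to be symmetric.  It only needs a fair
part of $K$ to lie in a moderate multiple of $-K$.

\begin{theorem} \label{thm:main}
	Let $K\subset\mathbb R^n$ be a convex body with $0\in\inte K$,
	let $\rho\ge1$, and put
	\[
		M=\ln\frac{|K|}{|K\cap(-\rho K)|}.
	\]
	Then every nonempty compact set $A\subset\mathbb R^n$
	satisfies
	\[
		N(A,\inte K)\le5\,\Phi\,\bigl(M+20(1+\rho)L\bigr)\log_2(4L).
	\]
\end{theorem}

Neither $N(A,\inte K)$ nor $\Phi$ changes if we translate $K$, or if
we apply the same invertible linear map to $A$ and $K$.

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
	Move the centre of $K$ to the origin and apply Theorem
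	\ref{thm:main} with $\rho=1$ and $M=0$.
\end{proof}

For general bodies we need the two-sided comparison of Bizeul and
Klartag \cite{bizeulklartag}, whose upper half for norms goes back to
Eldan and Lehec \cite{eldanlehec}.  It states that there are absolute
constants $C_0,\alpha>0$ with the following property.  Let $U$ be a
log-concave random vector in $\mathbb R^n$ with mean zero and identity
covariance matrix, let $G$ be a standard Gaussian vector, and let $p$
be the gauge of a convex body with the origin in its interior.  Then
\begin{equation} \label{eq:comparison}
	\kappa^{-1}\,\mathbb E\,p(G)\le\mathbb E\,p(U)\le
	\kappa\,\mathbb E\,p(G),\qquad\kappa=C_0\ln^\alpha(n+1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}]
	We may assume that a uniform random point $U$ of $K$ has mean
	zero and identity covariance matrix.  Let $p$ be the gauge of
	$K$, so that $p(U)\le1$ and $x\mapsto p(-x)$ is the gauge of
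	$-K$.  Applying \eqref{eq:comparison} to both gauges and using
	the symmetry of $G$, we get
	\[
		\mathbb E\,p(-U)\le\kappa\,\mathbb E\,p(-G)
		=\kappa\,\mathbb E\,p(G)\le\kappa^2\,\mathbb E\,p(U)
		\le\kappa^2.
	\]
	Put $\rho=2\kappa^2$.  By Markov's inequality, $U\in-\rho K$
	with probability at least $1/2$.  Hence $M\le\ln2$, and
	Theorem \ref{thm:main} gives the claim with $\beta=2\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main-proof}
Throughout this section and Section \ref{sec:propositions}, the data
$K,\rho,M,A,\Phi,L$ are as in Theorem \ref{thm:main}.  Distances and
diameters are measured in the norm whose unit ball is
\[
	B=K\cap(-K).
\]
A set is \emph{$r$-separated} if any two of its points are at distance
greater than $r$.  A maximal $r$-separated subset of a compact set is
finite, and the closed balls of radius $r$ around its points cover
that compact set.

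We use two propositions, whose proofs are postponed to Section
\ref{sec:propositions}.  The first one compares the number of points
in a separated set with its value of $\Phi$.  It will be applied in
both directions.

\begin{proposition} \label{prop:packing}
	If $0<r\le1$ and $S$ is a nonempty finite $r$-separated set,
	then
	\[
		\ln\#S\le M+\frac{1+\rho}{r}\ln\Phi(S).
	\]
\end{proposition}

The second one estimates the chance of covering a small piece of $A$
by one random translate.

\begin{proposition} \label{prop:probability}
	Let $0<\delta\le1/4$ and $\lambda=1-2\delta$.  Let $P\subseteq
	A$ have diameter at most $\delta$, and let $S\subseteq P$ be
	nonempty and finite.  If $v$ is a uniform random point of
	$A-\lambda K$, then $P\subset v+\inte K$ with probability at
	least
	\[
		\frac{\Phi(\lambda^{-1}S)}{\Phi}\,e^{-4\delta L}.
	\]
\end{proposition}

Now put
\[
	D=M+20(1+\rho)L,\qquad m=\lceil\log_2L\rceil,\qquad
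	\delta_j=2^{-j-2},\qquad\lambda_j=1-2\delta_j
\]
for $0\le j\le m$.  We construct families of \emph{pieces} of levels
$0,\dots,m$.  A piece of level $j$ will be a nonempty compact subset
of $A$ of diameter at most $\delta_j$.

Take a maximal $\frac18$-separated subset $S$ of $A$.  The pieces of
level $0$ are the sets $A\cap(s+\frac18B)$ for $s\in S$.  They cover
$A$.  Since $\Phi(S)\le\Phi$, Proposition \ref{prop:packing} shows
that their number is at most $\exp(M+8(1+\rho)L)\le e^D$.

Given a piece $P$ of level $j<m$, fix a maximal
$(\delta_j/4)$-separated subset $S_P$ of $P$.

\begin{definition}
	A piece $P$ of level $j<m$ is \emph{heavy} if $\#S_P>e^D$, and
	\emph{light} otherwise.
\end{definition}

Heavy pieces are not subdivided.  A light piece $P$ of level $j$ is
covered by the sets $P\cap(s+\frac{\delta_j}4B)$ for $s\in S_P$, which
have diameter at most $\delta_j/2=\delta_{j+1}$.  The sets obtained in
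this way from all light pieces of level $j$ are the pieces of level
$j+1$.

By induction, there are at most $e^{(j+1)D}$ pieces of level $j$.
Moreover, $A$ is the union of the heavy pieces and the pieces of level
$m$.  We cover these level by level.  For level $j$, let $v$ be a
uniform random point of $A-\lambda_jK$.

\emph{Case 1}: $j<m$ and $P$ is a heavy piece of level $j$.

As $\lambda_j<1$, the set $\lambda_j^{-1}S_P$ is still
$(\delta_j/4)$-separated.  Proposition \ref{prop:packing} gives
\[
	\ln\Phi(\lambda_j^{-1}S_P)\ge
	\frac{\delta_j}{4(1+\rho)}\,(D-M)=5\delta_jL.
\]
By Proposition \ref{prop:probability}, the translate $v+\inte K$
contains $P$ with probability at least
\[
	p_j=e^{\delta_jL}/\Phi.
\]

\emph{Case 2}: $P$ is a piece of level $m$.

Here $4\delta_mL\le1$.  Apply Proposition \ref{prop:probability} with
$S$ a single point of $P$.  The translate $v+\inte K$ contains $P$
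with probability at least
\[
	p_m=1/(e\Phi).
\]

In both cases, take $k_j=\lfloor(j+1)D/p_j\rfloor+1$ independent
copies of $v$.  Among the pieces of level $j$ that we have to cover,
the expected number contained in none of the resulting translates is
at most
\[
	e^{(j+1)D}e^{-p_jk_j}<1.
\]
So some choice of $k_j$ translates covers all of them.  Adding up the
levels, we obtain
\[
	N(A,\inte K)\le\sum_{j=0}^mk_j\le
	(m+1)D\,\Phi\Bigl(e+\sum_{j=0}^{m-1}e^{-\delta_jL}\Bigr)+(m+1).
\]

If $m\ge1$ then $L>2^{m-1}$, hence $\delta_jL>2^{m-1-j}/4$ for $j<m$.
Therefore
\[
	\sum_{j=0}^{m-1}e^{-\delta_jL}\le
	\sum_{i=0}^\infty e^{-2^i/4}<2.
\]
Finally, $D\Phi\ge40$ and $e+2+\frac1{40}<5$, while
$m+1\le\log_2(4L)$.  We conclude that
$N(A,\inte K)\le5\,\Phi D\log_2(4L)$, which is the assertion of Theorem
\ref{thm:main}. \qed

\section{Proofs of Theorem \ref{thm:lower} and Corollary
\ref{cor:piercing}}
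\label{sec:lower}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
	By \cite{openai}, there is an absolute constant $c_0>0$ such
	that for every large $n$ some centrally symmetric convex body
	$K\subset\mathbb R^n$ has $\vartheta(K)\ge c_0n\ln n$.  By
	John's theorem we may assume that $K$ lies between the
	Euclidean balls of radii $1$ and $\sqrt n$ around the origin.
	Thus
	\[
		[-n^{-1/2},n^{-1/2}]^n\subseteq K\subseteq
		[-n^{1/2},n^{1/2}]^n.
	\]

	Take $A=[0,n^2]^n$.  Translates of $A$ tile the space, so
	$\vartheta(K)\le N(A,K)\,|K|/|A|$.  We also have
	$|A-K|\le(1+2n^{-3/2})^n|A|\le e^2|A|$.  Hence
	\[
		N(A,K)\ge c_0n\ln n\cdot\frac{|A|}{|K|}\ge
		c_0e^{-2}\,\Phi\cdot n\ln n.
	\]
	The inclusions for $K$ give $(n^{3/2}/2)^n\le\Phi\le
	e^2n^{5n/2}$.  So $\Phi$ tends to infinity with $n$, and
	$L\le3n\ln n$ for large $n$.  The theorem follows with
	$c=c_0e^{-2}/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:piercing}]
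	Normalize $K$ so that $K=-K$ and $|K|=\epsilon$.  Every
	homothetic copy of volume at least $\epsilon$ contains a
	translate of $K$.  So it is enough to pierce the sets $x+K$
	for $x$ in
	\[
		A_0=\{x: x+K\subseteq\Omega\},
	\]
	and we may assume that $A_0$ is nonempty.  This set is
	bounded, since otherwise $\Omega$ would contain infinitely
	many disjoint translates of $K$.  Let $A$ be its closure.

	The open set $O=A+\inte K$ equals $A_0+\inte K$, so it lies in
	$\Omega$.  Each point of $A+K$ belongs to a translate of $K$
	whose interior is in $O$, hence $O$ has positive lower density
	at that point.  By Lebesgue's density theorem,
	$|A+K|=|O|\le1$.  Therefore $\Phi(A,K)\le1/\epsilon$.

	Theorem \ref{thm:symmetric} covers $A$ by at most
	$200\,\epsilon^{-1}\ell\log_2(4\ell)$ translates $v_i+K$.  As
	$x\in v_i+K$ is equivalent to $v_i\in x+K$, the points $v_i$
	form the required set.
\end{proof}

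\section{Proof of Theorem \ref{thm:facets}}
\label{sec:facets}
A direction $u$ \emph{illuminates} a boundary point $x$ of a convex
body $K$ if $x+tu\in\inte K$ for some $t>0$.  By a theorem of
Boltyanski \cite{boltyanski}, the least number of smaller homothetic
copies covering $K$ equals the least number of directions illuminating
its boundary.  For a polytope it suffices to illuminate the vertices,
because a direction that illuminates a vertex of a proper face also
illuminates the relative interior of that face.

For a polytope $P$, consider the finite families of directions with
nonnegative weights in which every vertex is illuminated by directions
of total weight at least $1$.  Let $w(P)$ be the infimum of the total
weight of such a family.  Gorodzha's theorem \cite[Theorem
1]{gorodzha} implies that $w(P)\le2^d$ for every $d$-dimensional
polytope $P$.  We combine it with the following recursion, in which
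each facet is considered in its own affine hull.

\begin{proposition} \label{prop:facets}
	If $P$ is a polytope of dimension $d\ge2$, then
	$w(P)\le\frac1d\sum_Fw(F)$, where the sum is over the facets
	of $P$.
\end{proposition}

Put $k=n-j\ge1$.  For $d\ge k$, let $w_d$ be the supremum of $w(P)$
over all $d$-dimensional polytopes with at most $d+k$ facets.  Then
$w_k\le2^k$.  A facet of such a polytope has at most $d-1+k$ facets,
so Proposition \ref{prop:facets} gives $w_d\le\frac{d+k}d\,w_{d-1}$
for $d>k$.  It follows that
\[
	w_n\le2^k\prod_{d=k+1}^n\frac{d+k}d
	=2^n\prod_{d=k+1}^n\Bigl(1-\frac{d-k}{2d}\Bigr)
	\le2^n\exp\Bigl(-\sum_{i=1}^j\frac i{2n}\Bigr)
	\le2^ne^{-j^2/(4n)}.
\]

Let $P$ be the polytope in the theorem.  Each vertex is determined by
the facets containing it, so $P$ has at most $2^{2n}$ vertices.  By
the greedy covering bound of Lov\'asz \cite{lovasz} and Stein
\cite{stein}, a set system on $q$ points has a cover of size at most
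$1+\ln q$ times the weight of any fractional cover.  Hence the
vertices of $P$ can be illuminated by at most
\[
	(1+2n\ln2)\,w(P)<3n\,e^{-j^2/(4n)}\,2^n
\]
directions.  The right-hand side is at most $2^n$ as soon as
$j\ge2\sqrt{n\ln(3n)}$. \qed

\section{Proofs of Propositions}
\label{sec:propositions}
\begin{proof}[Proof of Proposition \ref{prop:packing}]
	Let $T=K\cap(-\rho K)$, so that $|T|=e^{-M}|K|$.  Since
	$T\subseteq K$ and $-T\subseteq\rho K$, we have
	$T-T\subseteq(1+\rho)K$.  The set $T-T$ is symmetric about the
	origin, hence
	\[
		T-T\subseteq(1+\rho)B.
	\]

	Put $t=(1+\rho)/r\ge1$.  The set $tS$ is $(1+\rho)$-separated,
	so the sets $ts-T$ for $s\in S$ are pairwise disjoint.  All of
	them lie in $tS-K$.  Comparing volumes and applying Lemma
	\ref{lem:dilation}, we get
	\[
		\#S\cdot e^{-M}\le\Phi(tS)\le\Phi(S)^t.
	\]
	It remains to take logarithms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:probability}]
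	Suppose that $v\in S-\lambda K$, say $v=s-\lambda y$ with
	$s\in S$ and $y\in K$.  For every $x\in P$,
	\[
		x-v=(x-s)+\lambda y\in\delta B+\lambda K\subseteq
		(1-\delta)K\subset\inte K.
	\]
	Thus $P\subset v+\inte K$ whenever $v$ falls in the subset
	$S-\lambda K$ of $A-\lambda K$.  The probability of this event
	is
	\[
		\frac{|S-\lambda K|}{|A-\lambda K|}
		=\frac{|\lambda^{-1}S-K|}{|\lambda^{-1}A-K|}
		=\frac{\Phi(\lambda^{-1}S)}{\Phi(\lambda^{-1}A)}.
	\]
	Since $\lambda\ge1/2$, we have
	$\lambda^{-1}=1+2\delta/\lambda\le1+4\delta$.  By Lemma
	\ref{lem:dilation}, the denominator is at most
	$\Phi^{1+4\delta}\le\Phi\,e^{4\delta L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:facets}]
	For each facet $F$, choose a finite weighted family of
	directions parallel to $F$ that is admissible in the
	definition of $w(F)$.  Let $\nu_F$ be the inner normal of $F$.

	If a direction $u$ of this family illuminates a vertex $x$
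	within $F$, then $x+tu$ is in the relative interior of $F$ for
	some $t>0$.  Hence $x+t(u+\eta\nu_F)\in\inte P$ for all small
	$\eta>0$.  There are finitely many pairs $(u,x)$, so one value
	of $\eta$ serves them all.  Replace each $u$ by
	$u+\eta\nu_F$, and divide its weight by $d$.

	Every vertex of $P$ lies on at least $d$ facets.  The union of
	the new families therefore illuminates every vertex with total
	weight at least $1$.  Taking the infimum over the chosen
	families gives the claim.
\end{proof}

\end{document}
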